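\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\vphi}{\varphi}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rd}{\mathrm{rd}}

\title{Representations of conductor one\\ and smooth proper schemes over the Gaussian integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

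\begin{document}
\maketitle

\begin{abstract}
Abrashkin proved that a smooth proper scheme over $\Z[i]$ has no off-diagonal Hodge numbers in degree at most two. We study the underlying problem on Galois representations, in arbitrary dimension and beyond the Fontaine--Laffaille range. First we show that an everywhere crystalline $2$-adic representation of the Galois group of $\Q(i)$ with Hodge--Tate weights in $[0,5]$ is a successive extension of Hecke characters. This holds unconditionally if the reduction is unipotent, and under the generalized Riemann hypothesis in general. Under that hypothesis it follows that $h^{4,0}$ and $h^{0,4}$ are the only possible off-diagonal Hodge numbers over $\Z[i]$ in degree at most five. Secondly, we prove an unconditional analogue over $\Q$ for every regular prime $p\ge5$, for residually cyclotomic representations with weights in $[0,p+3]$. The bound $5$ is optimal, and so is $p+3$ for $p\ge7$.
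\end{abstract}

\tableofcontents

\section{Introduction}

A $p$-adic representation of the absolute Galois group of a number field $F$ has \emph{conductor one} if it is unramified at the finite places prime to $p$ and crystalline at those above $p$. The cohomology of a smooth proper scheme over the integers of $F$ has this property. In this paper we classify such representations when their weights are small. We assume nothing about dimension, self-duality or multiplicities of weights. The problem is the following:
\begin{quotation}
For which $r$ is every representation of conductor one with Hodge--Tate weights in $[0,r]$ a successive extension of characters?
\end{quotation}
Fontaine \cite{Fo1} proved that there is no non-zero abelian scheme over $\Z$ or $\Z[i]$. For a smooth proper scheme, the Hodge numbers $h^{a,b}$ with $a\ne b$ vanish for $a+b\le3$ over $\Z$ (Fontaine \cite{Fo3}, Abrashkin \cite{Ab}), and for $a+b\le2$ over $\Z[i]$ (Abrashkin \cite{Ab}). To our knowledge the range over $\Z[i]$ has not been improved, even under the generalized Riemann hypothesis (GRH). The results in degrees two and three use Fontaine--Laffaille theory, which requires a prime $p>r+1$ unramified in $F$. The discriminants of the torsion fields then grow too quickly with $r$. We work instead with the ramified prime $2$.

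For integers $a\equiv b\pmod 4$, let $\psi^{a,b}$ be the $2$-adic character of the Galois group of $\Q(i)$ which sends the geometric Frobenius at an odd prime $(z)$ to $z^a\bar z^b$. It has conductor one and weights $a,b$. We call a $p$-adic representation \emph{Eisenstein} if all Jordan--H\"older factors of its reduction are powers of the mod $p$ cyclotomic character. For $p=2$ this means that the reduction is unipotent. Our first result is as follows.

\begin{theorem}\label{MThm1}
Let $V$ be a $2$-adic representation of the absolute Galois group of $\Q(i)$ of conductor one, with Hodge--Tate weights in $[0,5]$. Assume one of the following:
\begin{enumerate}
\item[$(\mathrm a)$] $V$ is Eisenstein;
\item[$(\mathrm b)$] GRH holds for the Dedekind zeta functions of number fields unramified outside $2$.
\end{enumerate}
Then every Jordan--H\"older factor of $\bar\Q_2\otimes V$ is one of the characters $\psi^{a,b}$.
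\end{theorem}

\noindent
So under either assumption the Fontaine--Mazur and Langlands conjectures hold for the factors of $V$. The statement is false for $[0,6]$, even under (a); see Section \ref{remarks}. Thus, under GRH, the answer to the question for $F=\Q(i)$ and $p=2$ is exactly $r\le5$.

\begin{corollary}\label{Cor}
Assume GRH. Let $X$ be a smooth proper scheme over $\Z[i]$. Then the Hodge numbers of its generic fibre satisfy
\[
h^{a,b}=0\qquad\text{for}\quad a+b\le5,\quad a\ne b,\quad \{a,b\}\ne\{0,4\}.
\]
The only Jordan--H\"older factors of $H^4(X_{\bar\Q},\bar\Q_2)$ are $\psi^{2,2}$, $\psi^{4,0}$ and $\psi^{0,4}$. In particular, no Calabi--Yau threefold has a smooth proper model over $\Z[i]$.
\end{corollary}

The method also applies over $\Q$, uniformly in $p$.

\begin{theorem}\label{MThm2}
Let $p\ge5$ be a regular prime. Let $V$ be an Eisenstein $p$-adic representation of the absolute Galois group of $\Q$ of conductor one, with Hodge--Tate weights in $[0,p+3]$. Then $V$ is a successive extension of powers of the cyclotomic character.
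\end{theorem}

\noindent
For weights in $[0,p-2]$ this can be obtained by the d\'evissage of Fontaine and Abrashkin. For weights in $[0,p+4]$ it is false for every $p\ge7$.

The proofs use integral models of $(\vphi,\Gamma)$-modules. Their reductions modulo $p$ do not form an abelian category, so the usual d\'evissage is not available. However, a model induces models on all subquotients, and each of these has a degree. We first change the lattice until the reduction is semi-stable for this degree, with respect to subrepresentations of the \emph{global} Galois group. A computation in rank two then shows that the reduction is a successive extension of a single model of rank one. For odd $p$ this finishes the proof. For $p=2$ we go on to show that the Galois image lies in an algebra of rank at most four, and that this algebra is commutative. GRH is used only to prove that (b) implies (a). We are not able to remove it from that step.

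The paper is organized as follows. In Section 2 we define models and collect their basic properties. In Section 3 we construct semi-stable lattices and determine their reductions. In Section 4 we prove Theorem \ref{MThm2} and case (a) of Theorem \ref{MThm1}. In Section 5 we bound ramification, prove case (b) and Corollary \ref{Cor}, and show that the ranges of weights are optimal.

\medskip
\noindent
{\bf Convention.} Representations are continuous and finitely generated. We normalize weights so that $\Q_p(-1)$ has Hodge--Tate weight $1$. We take coefficients in $\Q_p$; finite extensions of $\Q_p$ are covered by restriction of scalars. Ramification groups and Herbrand functions are numbered as in \cite{Se}. ``Unramified outside $p$'' imposes no condition at infinity.

\section{Preliminaries}

\subsection{Notation}

We treat the following two cases together.
\[
\begin{array}{c|cccccc}
 & F & p & r & \xi & \nu & \chi(\gamma)\\ \hline
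(\mathrm G) & \Q(i) & 2 & 5 & 1+q^2 & q^2-1 & 5\\
(\mathrm R) & \Q & \text{regular},\ \ge5 & p+3 & 1+q+\dots+q^{p-1} & q-1 & 1+p
\end{array}
\]
Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $p$. Let $K$ be the completion of $F$ at its unique prime above $p$, and $G_K$ its absolute Galois group. Put $K_\infty=K(\mu_{p^\infty})$, $H=\Gal(\bar K/K_\infty)$ and $\Gamma=G_K/H$. We write $\chi$ for the cyclotomic character and $\omega$ for its reduction. The table specifies an element $\gamma\in\Gamma$.

Put $\mfS=\Z_p[\![u]\!]$ and $q=1+u$, with $\vphi(q)=q^p$ and $\sigma(q)=q^{\chi(\sigma)}$ for $\sigma\in G_K$. The table specifies elements $\xi,\nu\in\mfS$. Let $\cO$ be the $p$-adic completion of $\mfS[1/u]$, and put $E=\cO/p=\F_p(\!(u)\!)$. We denote by $v$ the valuation on $E$ and its extensions with $v(u)=1$. Modulo $p$ we have $v(\xi)=v(\nu)=2$ in case (G), and $v(\xi)=p-1$, $v(\nu)=1$ in case (R).

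In $E$ we have $\gamma u=u+u^4+u^5$ in case (G), and $\gamma u=u+u^p+u^{p+1}$ in case (R). Hence, for any uniformizer $t$ of $E$ and any integer $j\ne0$,
\begin{equation}\label{gamma}
v(\gamma t^j-t^j)=j+c\,p^{v_p(j)},\qquad c=3\ \text{ in case (G)},\quad c=p-1\ \text{ in case (R)}.
\end{equation}

\subsection{\'Etale $(\vphi,\Gamma)$-modules}

Let $C^\flat$ be the tilt of the completion of $\bar K$. Fix $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$, with $\zeta_4=i$ in case (G). We embed $\mfS$ in $A_{\mathrm{inf}}=W(\cO_{C^\flat})$ by $q\mapsto[\varepsilon^{1/4}]$ in case (G), and by $q\mapsto[\varepsilon^{1/p}]$ in case (R). Then $\xi$ generates the kernel of Fontaine's map $\theta$. Up to a power of Frobenius, $E$ is the field of norms of $K_\infty/K$, so $H=\Gal(E^{\mathrm{sep}}/E)$. Writing $\phi=\phi_{K_\infty/K}$, we have the following two facts for $w>0$ (\cite{Wi}, \S3.3 and \S4).
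\begin{enumerate}
\item[(W1)] The ramification group $\Gal(E^{\mathrm{sep}}/E)^w$ equals $H\cap G_K^{\phi(w)}$.
\item[(W2)] Let $L/K$ be finite Galois. Let $E'/E$ be the extension corresponding to $LK_\infty$, with uniformizer $\pi$ and normalized valuation $v_{E'}$. Then every $\sigma\in G_K^{\phi(w)}$ acts trivially on the residue field of $E'$, and $v_{E'}(\sigma\pi-\pi)\ge1+\psi_{E'/E}(w)$.
\end{enumerate}
The \emph{break} of a character $H\to\F_p$ is its upper ramification break over $E$, taken to be $0$ if it is unramified. The Artin--Schreier character of $g\in E$ has break at most $\max(0,-v(g))$. Equality holds if $v(g)$ is negative and prime to $p$.

For a $\Z_p$-representation $T$ of $G$, let $D(T)=(\widehat{\cO^{\mathrm{ur}}}\otimes T)^H$ be the \'etale $(\vphi,\Gamma)$-module of $T|_{G_K}$. The functor $D$ is exact, and $T=(\widehat{\cO^{\mathrm{ur}}}\otimes D(T))^{\vphi=1}$ (\cite{Fo2}).

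Apart from class field theory for characters, the next lemma is the only global input in Sections 3 and 4.

\begin{lemma}\label{global}
$(1)$ For every $j$, the map $H^1(G,\F_p(j))\to H^1(G_K,\F_p(j))$ is injective.

\noindent
$(2)$ In case $(\mathrm G)$, a class in $H^1(G,\F_2)$ either vanishes on $H$ or has break at least $5$ on $H$.

\noindent
$(3)$ In case $(\mathrm R)$, every class in $H^1(G,\F_p)$ vanishes on $H$. A non-zero class in $H^1(G,\F_p(1))$ has break greater than $1$ on $H$. Finally, $H^1(G,\F_p(2))=0$.
\end{lemma}

\begin{proof}
The class number of $F(\mu_p)$ is prime to $p$, and so is $[F(\mu_p):F]$. This gives (1). It also identifies $H^1(G,\F_p(j))$, by Kummer theory, with the $\omega^{1-j}$-part of the $p$-units of $F(\mu_p)$ modulo $p$-th powers.

Suppose that the largest upper break $y$ of a finite Galois extension $L/K$ is not a break of $K_\infty/K$. Then $G_K^y=(H\cap G_K^y)\,G_K^{y'}$ for $y'$ slightly larger than $y$. So $H\cap G_K^y$ acts non-trivially on $L$. By (W1), the extension of $E$ given by $L$ has largest break at least $\phi^{-1}(y)$.

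In case (G) the non-zero classes are those of $i$, $1+i$ and $1-i$. The first vanishes on $H$. The other two are classes of uniformizers, so they have break $4$ over $K$. The breaks of $K_\infty/K$ are $3,5,7,\dots$, and $\phi^{-1}(4)=5$. This proves (2).

In case (R) the first assertion is the Kronecker--Weber theorem. The group $H^1(G,\F_p(1))$ is generated by the class of $p$. The largest break of $\Q_p(\mu_p,p^{1/p})$ is $p/(p-1)$, which is not an integer, and $\phi^{-1}(p/(p-1))=2p-1$. The last assertion holds because the odd part of the $p$-units modulo $p$-th powers is $\mu_p$, and $\omega^{-1}\ne\omega$.
\end{proof}

\subsection{Models}

The following is a variant of the Wach modules of \cite{Be}.

\begin{definition}
Let $T$ be a representation of $G$ which is free over $\Z_p$ (resp.\ over $\F_p$). A \emph{model} of $T$ is a finite free $\mfS$-submodule (resp.\ $\F_p[\![u]\!]$-submodule) $M\subset D(T)$ such that
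\begin{enumerate}
\item[(1)] $\cO\otimes_\mfS M=D(T)$, and $M$ is stable under $\vphi$ and $\Gamma$;
\item[(2)] the submodule generated by $\vphi(M)$ contains $\xi^rM$;
\item[(3)] $\Gamma$ acts trivially on $M/\nu M$.
\end{enumerate}
\end{definition}

For a basis $m$ of $M$, written as a row, we put $\vphi(m)=mP$ and $\sigma(m)=mC_\sigma$. The conditions on $\vphi$ and $\Gamma$ say that the matrices
\begin{equation}\label{integral}
P,\qquad \xi^rP^{-1},\qquad \nu^{-1}(C_\sigma-1)
\end{equation}
are integral. We define the \emph{degree} and the \emph{slope} of $M$ by
\[
\deg M=\frac{v(\det P\bmod p)}{p-1},\qquad \mu(M)=\frac{\deg M}{\operatorname{rank}M}.
\]

\begin{proposition}\label{exist}
A stable lattice $T$ in a representation of conductor one with Hodge--Tate weights in $[0,r]$ has a model. In case $(\mathrm G)$, one of $T$ and $T^\vee(-5)$ has a model of slope at most $5$.
\end{proposition}

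\begin{proof}
We use the theorem of Bhatt and Scholze (\cite{BS}, Theorem 5.6): \'etale realization is a tensor equivalence from prismatic $F$-crystals in vector bundles on $\cO_K$ to lattices in crystalline representations of $G_K$. If the weights lie in $[0,r]$, the Frobenius of the crystal $\mathcal E$ is a map $\vphi^*\mathcal E\to\mathcal E$ with cokernel killed by the $r$-th power of the prismatic ideal (see also \cite{DL}, \S4.1).

The pair $(\mfS,(\xi))$ is a bounded prism over $\cO_K$. The group $G_K$ acts on it, and the map to $(A_{\mathrm{inf}},\ker\theta)$ is equivariant. Let $M$ be the value on $\mfS$ of the crystal attached to $T$. Then $T=(W(C^\flat)\otimes M)^{\vphi=1}$, so $\cO\otimes M=D(T)$. This gives conditions (1) and (2). The ring $\mfS/\nu$ is $p$-torsion free, $\vphi(\nu)\in\nu\mfS$, and $\xi\equiv p\pmod\nu$. So $(\mfS/\nu,(p))$ is a quotient prism on which $G_K$ acts trivially. The value of the crystal on it is $M/\nu M$, which gives (3).

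In case (G), the Frobenius matrix for $T^\vee(-5)$ is a unit multiple of $\xi^5\cdot{}^tP^{-1}$. So the two slopes add up to $10$.
\end{proof}

\subsection{Some fundamental properties}

The models of $\F_p(j)=\F_px$ have the form $u^a\F_p[\![u]\!]x$. Such a model has degree $a$, and condition (3) forces $\omega^j=\omega^{-a}$.

Part (1) of the next lemma is the scheme-theoretic closure of Raynaud \cite{Ra}. It was carried over to Kisin modules by Liu (\cite{Li}, Lemma 2.3.6), and to Kisin modules with Galois action by Ozeki (\cite{Oz}, \S4.2).

\begin{lemma}\label{closure}
Let $N$ be a model of an $\F_p$-representation $U$, and let $W\subset U$ be a subrepresentation.

\noindent
$(1)$ The modules $N_W=N\cap D(W)$ and $N/N_W$ are models of $W$ and $U/W$. Their degrees add up to $\deg N$.

\noindent
$(2)$ If $N'\subset N$ is another model of $U$, then $\deg N'\ge\deg N$.

\noindent
$(3)$ Suppose $U=T/pT$ and $N=M/pM$, where $M$ is a model of a lattice $T$. Let $T'\subset T$ and $M'\subset M$ be the inverse images of $W$ and $N_W$. Then $M'$ is a model of $T'$. The sequence $0\to U/W\to T'/pT'\to W\to0$ induces an exact sequence
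\[
0\to N/N_W\to M'/pM'\to N_W\to0.
\]
In particular $\deg M'=\deg M$.
\end{lemma}

\begin{proof}
(1) The submodule $N_W$ is saturated. In a basis adapted to it, the matrices \eqref{integral} are block upper triangular. Their diagonal blocks are the corresponding matrices for $N_W$ and $N/N_W$.

(2) If $B$ is the matrix of the inclusion, then $P'=B^{-1}P\vphi(B)$. So $\deg N'=\deg N+v(\det B)$.

(3) Lift an adapted basis to a basis $m_1,\dots,m_d$ of $M$, with $m_1,\dots,m_s$ lifting a basis of $N_W$. Then $M'$ is free on $m_1,\dots,m_s,pm_{s+1},\dots,pm_d$. The lower left blocks of the matrices \eqref{integral} are divisible by $p$. So these matrices remain integral in the new basis, and the exact sequence can be read off from it.
\end{proof}

\section{Semi-stable lattices}

In this section we show that an irreducible Eisenstein representation has a lattice whose reduction is built from a single model of rank one. Subrepresentations always mean subrepresentations for $G$.

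\subsection{Existence}

\begin{definition}
A model $N$ of an $\F_p$-representation $U$ is \emph{slope semi-stable} if $\mu(N_W)\ge\mu(N)$ for every non-zero subrepresentation $W\subset U$.
\end{definition}

Slopes of this kind were introduced by Fargues \cite{Fa} for finite flat group schemes, and were studied for Kisin modules and their variants in \cite{LW} and \cite{CP}. The next proof is Langton's algorithm \cite{La}, applied to the global group.

\begin{proposition}\label{Langton}
Let $V$ be an irreducible $\Q_p$-representation of $G$. Suppose that some stable lattice has a model of slope $\mu$. Then some stable lattice has a model of slope $\mu$ whose reduction is slope semi-stable.
\end{proposition}

\begin{proof}
Let $M$ be a model of $T$ of slope $\mu$, and put $U=T/pT$ and $N=M/pM$. For a subrepresentation $W\subset U$ put $d(W)=\deg N_W-\mu\dim W$. Choose $W$ with $d(W)$ minimal, and of largest dimension subject to this. If $d(W)=0$ we are done. Otherwise $W\ne0,U$, and we pass to $(T',M')$ as in Lemma \ref{closure} (3).

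Let $W'\subset T'/pT'$ be a subrepresentation. Let $W_1\subset U$ be the inverse image of $W'\cap(U/W)$, and let $W_2$ be the image of $W'$ in $W$. By Lemma \ref{closure},
\[
d(W')\ge\bigl(d(W_1)-d(W)\bigr)+d(W_2).
\]
The first term is positive unless $W_1=W$, and the second is at least $d(W)$. So $d(W')\ge d(W)$, and equality implies that $W'\to W$ is injective.

Suppose that the process never stops. We obtain lattices $T_0\supsetneq T_1\supsetneq\cdots$ with chosen subrepresentations $T_{j+1}/pT_j$. The minimal values of $d$ are negative, non-decreasing and have bounded denominators, so they become constant. After that the dimensions of the chosen subrepresentations do not increase, so they also become constant. Discarding finitely many terms, we find that $T_{j+2}/pT_{j+1}\to T_{j+1}/pT_j$ is bijective for all $j$. Thus $T_{j+2}+pT_j=T_{j+1}$, and by induction $T_j+pT_0=T_1$ for all $j\ge1$. By compactness, $\bigcap_jT_j$ maps onto $T_1/pT_0\ne0$. But $\bigcap_jT_j$ has infinite index in $T_0$. This contradicts the irreducibility of $V$.
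\end{proof}

\subsection{Models of rank two}

\begin{lemma}\label{ranktwo}
Let $N$ be a model of an Eisenstein $\F_p$-representation $U$ of dimension two. Let $W\subset U$ be a stable line, and put $a=\deg N_W$ and $b=\deg N/N_W$. If $a>b$, then there is a stable line $W'\subset U$ with $\deg N_{W'}<a$.
\end{lemma}

\begin{proof}
Put $n=a-b\ge1$. The representation $U$ is an extension of $\F_p(-b)$ by $\F_p(-a)$. Let $\eta\in H^1(G,\F_p(-n))$ be its class. Choose a basis $u^ae_1,u^be_2$ of $N$, where $e_1$ generates $W$ and $e_2\in D(U)$ lifts a generator of $U/W$. Write
\[
\vphi(e_2)=e_2+ge_1,\qquad \sigma(e_2)=\omega^{-b}(\sigma)(e_2+h_\sigma e_1),\qquad h=h_\gamma .
\]
Up to sign, $\eta|_H$ is the Artin--Schreier character of $g$. The off-diagonal entries of $P$ and $P^{-1}$ have valuations $pb-a+v(g)$ and $b-pa+v(g)$. So the integrality of \eqref{integral}, and the relation $\gamma\vphi=\vphi\gamma$, give
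\begin{equation}\label{three}
(p+1)n-2v(g)\le r\,v(\xi),\qquad v(h_\sigma)\ge n+v(\nu),\qquad \gamma g-g=h^p-h .
\end{equation}
We first show that $v(g)>0$ for a suitable choice of $e_2$.

\emph{Case} (G). By \eqref{three} we have $v(g)\ge-3$ and $v(\gamma g-g)\ge3$. By Lemma \ref{global} (2), $\eta$ vanishes on $H$. So $g=f^2+f$ with $f\in E$ and $v(f)\ge-1$. If $v(f)=-1$, then $v(\gamma f-f)=2$ by \eqref{gamma}. This gives $v(\gamma g-g)=2$, a contradiction. So $f\in\F_2[\![u]\!]$ and $v(g)>0$.

\emph{Case} (R). Let $\Delta$ be the torsion subgroup of $\Gamma$. Choose a uniformizer $t$ of $E$ on which $\Delta$ acts by $\omega$. Replace $e_2$ by its projection to the $\omega^{-b}$-eigenspace of $\Delta$. By \eqref{three} we still have a basis of $N$. Now $g$ and $h$ lie in $t^n\F_p(\!(t^{p-1})\!)$, so
\begin{equation}\label{R}
v(\gamma g-g)=v(h)\ge n+p-1 .
\end{equation}
Suppose that $j=v(g)\le0$, and write $j=n-(p-1)s$ with $s\ge1$. The first inequality of \eqref{three} reads $n+2s\le p+3$. By \eqref{gamma} and \eqref{R}, $p$ divides $j$, and so $p$ divides $n+s$. Hence
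\[
n=p-s,\qquad j=p(1-s),\qquad s\in\{1,2,3\},\qquad \eta\in H^1(G,\F_p(s-1)).
\]
Write $g=\kappa t^j+g_1$ with $\kappa\in\F_p^\times$ and $v(g_1)>j$. We have $v(\gamma t^j-t^j)\ge j+p(p-1)=pn\ge n+p-1$. So $g_1$ also satisfies $v(\gamma g_1-g_1)\ge n+p-1$. If $v(g_1)\le0$, then $v(g_1)$ is again divisible by $p$. It is also congruent to $j$ modulo $p-1$, so it is at least $j+p(p-1)>0$, which is absurd. Thus $v(g_1)>0$.

It follows that $\pm\eta|_H$ is the Artin--Schreier character of $\kappa t^{1-s}$. This character is non-zero and has break $s-1$. For each of $s=1,2,3$ this contradicts Lemma \ref{global} (3). So $v(g)>0$.

In both cases we may now put $f=\sum_{l\ge0}g^{p^l}$ and $x=e_2+fe_1$. Then $\vphi(x)=x$, so $x\in U$. For $\sigma\in G_K$, the element $\sigma x-\omega^{-b}(\sigma)x$ lies both in $\F_pe_1$ and in $u\F_p[\![u]\!]e_1$. So it is zero, and $W'=\F_px$ splits $U$ over $G_K$. By Lemma \ref{global} (1) we get $\eta=0$. If $\omega^n\ne1$, then $W'$ is the only $G_K$-stable complement of $W$. If $\omega^n=1$, then $G$ acts on $U$ by scalars. In either case $W'$ is $G$-stable. Its degree is $\max(b,a-v(f))<a$.
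\end{proof}

\subsection{Structure of the reduction}

\begin{definition}
A model $N$ of $U$ is \emph{pure of slope $a$} if $U$ has a full flag of subrepresentations such that all the induced models of the graded pieces have degree $a$.
\end{definition}

\begin{proposition}\label{pure}
A slope semi-stable model of a non-zero Eisenstein $\F_p$-representation is pure.
\end{proposition}

\begin{proof}
Let $N$ be any model of a non-zero Eisenstein $U$. We first show, by induction on $\dim U$, that there is a stable line of degree at most $\mu(N)$. Choose a stable line $W$ of minimal degree $a$. If $U\ne W$, then $U/W$ has a stable line of degree $b\le\mu(N/N_W)$. Apply Lemma \ref{ranktwo} to its inverse image in $U$. By the minimality of $a$ we get $a\le b$. Hence $a\le\mu(N)$.

If $N$ is slope semi-stable, then $a=\mu(N)$. So $N/N_W$ is either zero or slope semi-stable of slope $a$. We conclude by induction.
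\end{proof}

\section{Eisenstein representations}

In Theorem \ref{MThm1} (a) and Theorem \ref{MThm2} we may assume that $V$ is irreducible over $\Q_p$. By Propositions \ref{exist}, \ref{Langton} and \ref{pure}, some lattice $T\subset V$ has a model $M$ whose reduction is pure of some slope $a$. In case (G) we may assume $a\le5$, after replacing $V$ by $V^\vee(-5)$ if necessary.

\subsection{Proof of Theorem \ref{MThm2}}

All Jordan--H\"older factors of $T/pT$ equal $\omega^{-a}$. So $G$ acts on $V(a)$ through a pro-$p$ group. The maximal pro-$p$ quotient of $G$ is procyclic, because $H^1(G,\F_p)$ has dimension one. Thus $\bar\Q_p\otimes V$ is a sum of characters. A crystalline character of $G_{\Q_p}$ is an unramified twist of a power of $\chi$, and $\Q$ has no unramified extension. So each of these characters is a power of $\chi$. \qed

\subsection{The coefficient algebra}

In the rest of the paper we are in case (G). Put $w=1+q$. Then $\mfS=\Z_2[\![w]\!]$, $w\equiv u\pmod2$ and $\vphi(u)=uw$. Let $d=\dim V$. Let $\cJ\subset M_d(\Z_2)$ be the set of matrices which are strictly upper triangular modulo $2$. It is closed under products, it contains $2$, and its powers tend to zero.

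Choose a basis $m$ of $M$ adapted to a flag as in the definition of purity, lifting the generators $u^a$ of the graded pieces. In the basis $u^{-a}m$ of $D(T)$, the matrices of $\vphi$ and $\sigma$ are
\[
A=w^{-a}P\in1+\cJ\otimes w^{-a}\mfS,\qquad B_\sigma=(u/\sigma u)^aC_\sigma\in1+\cJ\otimes\mfS .
\]
They satisfy
\begin{equation}\label{commute}
B_\sigma\,\sigma(A)=A\,\vphi(B_\sigma).
\end{equation}
The following normal form is in the spirit of the canonical extensions of Katz and Gabber.

\begin{lemma}\label{normal}
The basis can be chosen so that $A$ is a polynomial in $w^{-1}$ of degree at most $a$.
\end{lemma}

\begin{proof}
Let $A_+$ be the part of $A$ involving positive powers of $w$. Suppose that $A_+\in\cJ^k\otimes\mfS$, as holds for $k=1$. The map $1-\vphi$ is bijective on $u\F_2[\![u]\!]$. So there is $b\in\cJ^k\otimes\mfS$ with $b-\vphi(b)\equiv A_+$ modulo $2\cJ^k\otimes\mfS$. Changing the basis by $1+b$ replaces $A$ by
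\[
(1+b)^{-1}A\,\vphi(1+b)\equiv A-b+\vphi(b)\pmod{\cJ^{k+1}\otimes w^{-a}\mfS}.
\]
The new $A_+$ lies in $\cJ^{k+1}\otimes\mfS$. These changes of basis converge.
\end{proof}

Fix such a basis. Let $\cR\subset M_d(\Z_2)$ be the $\Z_2$-algebra generated by the coefficients of $A-1$ and of all the $B_\sigma-1$, expanded in $w$. Let $\mfm$ be the two-sided ideal generated by these coefficients and $2$. Then $\cR/\mfm=\F_2$ and $\mfm\subset\cJ$. So $\bar\cR=\cR/2\cR$ is a finite local ring. We write $\mfn$ for its maximal ideal.

\begin{lemma}\label{algebra}
$(1)$ In a suitable basis of $T$, the group $G$ acts by a homomorphism $\rho\colon G\to1+\mfm$. For $\sigma\in H$ we have $\rho(\sigma)=\Omega^{-1}\sigma(\Omega)$, where $\Omega\in1+\mfm\otimes\widehat{\cO^{\mathrm{ur}}}$ satisfies $A\vphi(\Omega)=\Omega$.

\noindent
$(2)$ In $\bar\cR(\!(u)\!)$ we have $B_\sigma\in1+u^2\mfn[\![u]\!]$, and $A^{-1}$ has a pole of order at most $10-a$.
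\end{lemma}

\begin{proof}
(1) Since $\vphi-1$ is surjective on $E^{\mathrm{sep}}$, we can solve $A\vphi(\Omega)=\Omega$ modulo successive powers of $\mfm$. The columns of $\Omega$ give a basis of $T$. In this basis $\sigma\in G_K$ acts by $\Omega^{-1}B_\sigma\sigma(\Omega)$. This matrix lies in $M_d(\Z_2)$ and in $1+\mfm\otimes\widehat{\cO^{\mathrm{ur}}}$, hence in $1+\mfm$. The image of $G$ is a pro-$2$ group, and $G_K$ maps onto its Frattini quotient by Lemma \ref{global} (1). So $\rho(G)=\rho(G_K)$.

(2) Put $Q=M_d(\Z_2)/\cR$. This is a finitely generated $\Z_2$-module. So $Q\otimes\mfS\to Q\otimes\cO$ is injective, that is, $(\cR\otimes\cO)\cap M_d(\mfS)=\cR\otimes\mfS$. The matrices $\nu^{-1}(C_\sigma-1)$ and $\xi^5P^{-1}$ lie in this intersection. Now reduce modulo $2\cR$, and use $\sigma u/u\equiv1\pmod{(2,u^3)}$.
\end{proof}

\begin{proposition}\label{four}
There are $X,Y\in\mfn$ such that $1,X,Y,X^2$ span $\bar\cR$ over $\F_2$.
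\end{proposition}

\begin{proof}
We compute in $\bar\cR(\!(u)\!)$, where $\vphi$ and $\Gamma$ act on $u$ only. Write
\[
A=1+\alpha,\qquad \alpha=\sum_{j=0}^5A_ju^{-j},\qquad B_\gamma=1+\beta .
\]
Put $X=A_1$ and $Y=A_4$. We shall use
\[
\delta:=\gamma(u^{-1})-u^{-1}=u^2+u^3+u^5+O(u^7).
\]

\emph{First order.} Let $\lambda\colon\mfn/\mfn^2\to\F_2$ be a linear form. Put $g=\lambda(\alpha)$ and $h_\sigma=\lambda(B_\sigma-1)\in u^2\F_2[\![u]\!]$. By \eqref{commute} we have $\sigma g-g=h_\sigma^2+h_\sigma$. If $v(g)=-5$, then $v(\gamma g-g)=-2$ by \eqref{gamma}, which is impossible. So $v(g)\ge-4$.

The map $\sigma\mapsto\lambda(\rho(\sigma)-1)$ is a character of $G$. By Lemma \ref{algebra} (1), its restriction to $H$ is the Artin--Schreier character of $g$. By Lemma \ref{global} (2) this restriction is trivial. Since $g$ is a polynomial in $u^{-1}$, it follows that
\[
g=f^2+f,\qquad f=\lambda(X)u^{-1}+\lambda(Y)u^{-2}.
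\]
Moreover $h_\sigma=\sigma f-f$, because both sides have positive valuation and the same image under $\vphi-1$. If $\lambda(X)=\lambda(Y)=0$, then $\lambda$ kills all the generators of $\mfn$, so $\lambda=0$. Thus $X$ and $Y$ span $\mfn/\mfn^2$. Modulo $\mfn^2$ we have
\begin{align*}
\alpha&\equiv Yu^{-4}+(X+Y)u^{-2}+Xu^{-1},\\
\beta&\equiv X\delta+Y\delta^2=Xu^2+Xu^3+Yu^4+Xu^5+O(u^6),
\end{align*}
and $\gamma\alpha\equiv\alpha+O(u^2)$.

\emph{Second order.} Equation \eqref{commute} for $\gamma$ reads
\begin{equation}\label{second}
\gamma\alpha-\alpha=\vphi\beta-\beta+\alpha\,\vphi(\beta)-\beta\,\gamma(\alpha).
\end{equation}
Up to terms in $O(u^2)$, the series $\gamma u^{-j}-u^{-j}$ is zero for $j=0,1,2,4$. It is $1+u$ for $j=3$, and $u^{-2}+u^{-1}+u$ for $j=5$. Compare the coefficients of $u^{-2}$, $u^0$ and $u^1$ in \eqref{second}. Modulo $\mfn^3$ we get
\begin{align*}
A_5&\equiv XY,\\
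A_3&\equiv YX+X(X+Y)+Y^2,\\
A_3+A_5&\equiv X^2+X(X+Y)+XY=0 .
\end{align*}
Therefore $X^2+YX+Y^2\equiv0$.

Next, $A^{-1}\equiv1+\alpha+\alpha^2$ modulo $\mfn^3$. Its coefficients of $u^{-8}$ and $u^{-6}$ are $Y^2$ and $XY+YX$. We apply Lemma \ref{normal} and Lemma \ref{algebra} (2).
\begin{itemize}
\item If $a\le3$, then $Y=0$.
\item If $a=4$, then $XY\equiv A_5=0$ and $Y^2\equiv0$.
\item If $a=5$, then $XY\equiv YX$ and $Y^2\equiv0$.
\end{itemize}
So in every case $Y^2\equiv0$, $YX\equiv X^2$, and $XY$ is congruent to $0$ or $X^2$. Thus $X^2$ spans $\mfn^2/\mfn^3$. Modulo $\mfn^4$ we have $X^3\equiv YX^2\equiv Y^2X\equiv0$. Hence $\mfn^3=\mfn^4$, and so $\mfn^3=0$.
\end{proof}

\subsection{Proof of Theorem \ref{MThm1} (a)}

The algebra $\cR[1/2]$ contains $\rho(G)$. So it acts faithfully and irreducibly on $\Q_2^d$, and is therefore simple. By Proposition \ref{four} its dimension is at most four.

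Suppose that it is not commutative. Then it is central simple of dimension four over $\Q_2$. So $\dim\bar\cR=4$, which forces $X^2\ne0$. A lift $\tilde X\in\mfm$ of $X$ is topologically nilpotent, so its reduced trace and reduced norm lie in $2\Z_2$. Its quadratic equation gives $\tilde X^2\in2\cR$, a contradiction.

Thus $\rho(G)$ is abelian, and $\bar\Q_2\otimes V$ is a sum of characters. Under local class field theory, a crystalline character of $G_K$ is algebraic on all of $\cO_K^\times$. Since $\Z[i]$ is a principal ideal domain with four units, the characters of conductor one are exactly the $\psi^{a,b}$. \qed

\section{Ramification of the reduction}

In this section we show that, under GRH, every $V$ as in Theorem \ref{MThm1} is Eisenstein. We say that a finite Galois extension of $\Q$ has \emph{depth at most $y$} if it is unramified outside $2$ and $G_{\Q_2}^{y'}$ acts trivially on it for all $y'>y$. This property is preserved by composita.

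\subsection{A ramification bound}

Bounds of the following type go back to Fontaine \cite{Fo1}; for higher weights see \cite{Ha} and \cite{CL}. Wach modules were used for this purpose by \v Coupek \cite{Co}, over an absolutely unramified base.

\begin{proposition}\label{ramif}
Let $U$ be an $\F_2$-representation of $G$ which has a model $N$. Then $G_{\Q_2}^y$ acts trivially on $U$ for $y>17/4$.
\end{proposition}

\begin{proof}
The function $\phi_{K_\infty/\Q_2}$ is piecewise linear with vertices $(2^n-1,n)$. So it sends $19$ to $17/4$. Let $\sigma\in G_{\Q_2}^y$. Then $\sigma\in G_K^{\phi(w_0)}$ for some real $w_0>19$, and $\chi(\sigma)\equiv1\pmod{32}$.

The operator $\gamma-1$ maps $u^jN$ into $u^{j+2}N$. So $\gamma^8-1=(\gamma-1)^8$ maps $N$ into $u^{16}N$. Since $\chi(\gamma^8)$ generates $1+32\Z_2$, we get $C_\sigma\equiv1\pmod{u^{16}}$.

The dual of $U$ is the group of row vectors $x$ over $E^{\mathrm{sep}}$ with $x^{(2)}=xP$, where $x^{(2)}$ denotes the vector of squares. The action of $\sigma$ is $x\mapsto\sigma(x)C_\sigma^{-1}$. As $P$ and $u^{10}P^{-1}$ are integral, a non-zero solution has $0\le v(x)\le10$. So it suffices to prove that $v(\sigma x-x)>10$ for every solution $x$.

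Let $E'/E$ be the splitting field of $U|_H$, with inertia group $I$. Write $E'=k'(\!(\pi)\!)$. Then $u=f(\pi)$ and $x=x(\pi)$, where $f$ and the entries of $x$ are power series over $k'$. For $\lambda>0$, define the Gauss valuation on $\cO_{E'}[\![z]\!]$ by $v_\lambda(\sum a_jz^j)=\min(v(a_j)+j\lambda)$. By Weierstrass preparation, $f(\pi+z)-u$ is a unit times $\prod_{\tau\in I}(z+\pi-\tau\pi)$. By \cite{Se}, IV, \S3, Lemma 3,
\[
v_\lambda(f(\pi+z)-u)=\sum_{\tau\in I}\min(\lambda,v(\tau\pi-\pi))=1+\phi_{E'/E}(|I|\lambda-1).
\]
Put $\lambda_0=(1+\psi_{E'/E}(w_0))/|I|$. For $\lambda\ge\lambda_0$ the right hand side is at least $1+w_0$.

Consider $\Theta(z)=x(\pi+z)-x(\pi)$, which we may assume to be non-zero. It satisfies
\[
\Theta^{(2)}=\Theta P(u)+x(\pi+z)\bigl(P(f(\pi+z))-P(u)\bigr).
\]
So for $\lambda\ge\lambda_0$ we have
\[
v_\lambda(\Theta)+10\ge v_\lambda(\Theta P(u))\ge\min(2v_\lambda(\Theta),\,1+w_0).
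\]
Hence $v_\lambda(\Theta)$ avoids the non-empty open interval $(10,w_0-9)$. It is a continuous function of $\lambda$. It tends to infinity with $\lambda$, since $\Theta(0)=0$. Therefore $v_{\lambda_0}(\Theta)\ge w_0-9>10$. By (W2), $\sigma$ is trivial on $k'$ and $v(\sigma\pi-\pi)\ge\lambda_0$. So $\sigma x-x=\Theta(\sigma\pi-\pi)$ has valuation greater than $10$.
\end{proof}

\subsection{Number fields of depth at most $17/4$}

We write $\rd(L)$ for the root discriminant of a number field $L$.

\begin{lemma}\label{Odlyzko}
Let $L$ be a totally imaginary field of degree $n$ whose zeta function satisfies GRH. Then $\log\rd(L)\ge3.647-2090/n$.
\end{lemma}

\begin{proof}
Let $\Phi$ be Odlyzko's test function. It is even, supported on $[-b,b]$, and given by
\[
\Phi(x)=(1-x/b)\cos(\pi x/b)+\pi^{-1}\sin(\pi x/b)\qquad(0\le x\le b).
\]
Under GRH the explicit formula gives (\cite{Po}; \cite{Od}, \S2)
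\[
\log\rd(L)\ge\gamma_0+\log8\pi-\int_0^\infty\frac{1-\Phi(x)}{2\sinh(x/2)}\,dx-\frac4n\int_0^\infty\Phi(x)\cosh(x/2)\,dx .
\]
Here $\gamma_0$ is Euler's constant, and $\gamma_0+\log8\pi>3.8013$. Take $b=21$.

On $[0,b]$ we have $-\Phi'(x)=(\pi/b)(1-x/b)\sin(\pi x/b)$. So $1-\Phi(x)\le\pi^2x^2/2b^2-\pi^2x^3/3b^3$ there. For $x>b$ we have $1-\Phi(x)\le\pi^2x^2/2b^2$. The integrals of $x^2$ and $x^3$ against $dx/2\sinh(x/2)$ are $14\zeta(3)$ and $\pi^4$. So the first integral is at most
\[
\frac{7\pi^2\zeta(3)}{b^2}-\frac{\pi^6}{3b^3}+\frac{\pi^2}{3b^3}\int_b^\infty\frac{x^3\,dx}{2\sinh(x/2)}<0.1884-0.0346+0.0003=0.1541 .
\]
The function $\Phi$ is $2/b$ times the convolution square of $\cos(\pi x/b)$ restricted to $[-b/2,b/2]$. Hence
\[
4\int_0^\infty\Phi(x)\cosh(x/2)\,dx=\frac{256\pi^2b\cosh^2(b/4)}{(b^2+4\pi^2)^2}<2090 .\qedhere
\]
\end{proof}

Let $L$ be totally imaginary of depth at most $17/4$, with ramification groups $I^y$ at a prime above $2$. The different has $2$-adic valuation $\int_{-1}^\infty(1-|I^y|^{-1})\,dy$. Thus
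\[
\log_2\rd(L)=\frac{21}4-\epsilon(L),\qquad \epsilon(L)=\int_{-1}^{17/4}\frac{dy}{|I^y|}.
\]
Since $\frac{21}4\log2<3.6391$, Lemma \ref{Odlyzko} gives, under GRH,
\begin{equation}\label{degree}
[L:\Q]\,\bigl(0.0079+\epsilon(L)\log2\bigr)\le2090 .
\end{equation}
Most of this degree is accounted for by the following $2$-extensions.

\begin{lemma}\label{aux}
For $m=7,8,9,10$ there is a Galois $2$-extension $F_m/\Q$, containing $i$, of degree at least $2^m$ and of depth at most $15/4$, $4$, $33/8$, $17/4$ respectively.
\end{lemma}

\begin{proof}
Let $k=\Q(\mu_{16})$ if $m=7$, and $k=\Q(\mu_{32})$ otherwise. Let $\mfp$ be its prime above $2$. Let $F_m$ be the maximal $2$-extension of $k$ in the ray class field modulo $\mfp^{2m}$. It is Galois over $\Q$. Its depth is at most $\phi_{k_\mfp/\Q_2}(2m-1)$, which is the stated number.

The group $(\cO_k/\mfp^{2m})^\times$ has order $2^{2m-1}$. Every unit of $k$ is a root of unity times a real unit. The image of the real units has order at most $2^{m-1}$. There are $[k:\Q]$ roots of unity modulo $\pm1$. So $[F_m:k]\ge2^m/[k:\Q]$.
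\end{proof}

We use the following theorem of Jones \cite{Jo}, whose proof involves a computer search: \emph{no number field of degree between $9$ and $15$ is unramified outside $2$.}

\begin{proposition}\label{twogroup}
Assume GRH. Then every finite Galois extension $L/\Q$ of depth at most $17/4$ is a $2$-extension.
\end{proposition}

\begin{proof}
We may assume that $L$ contains $F_7,\dots,F_{10}$. Put $\mathcal G=\Gal(L/\Q)$. Let $L_0$ be the maximal Galois $2$-extension of $\Q$ in $L$, and put $\mathcal N=\Gal(L/L_0)$. Suppose $\mathcal N\ne1$. Replacing $L$ by a subfield containing $L_0$, we may assume that $\mathcal N$ is a minimal normal subgroup of $\mathcal G$. It is not a $2$-group. By \eqref{degree} and $[L_0:\Q]\ge2^{10}$, we have $|\mathcal N|\le258$.

Suppose that $\mathcal N$ is not abelian. Then it is $A_5$ or $\mathrm{PSL}_2(\F_7)$. So $\mathcal G$ has one of $A_5$, $S_5$, $\mathrm{PSL}_2(\F_7)$, $\mathrm{PGL}_2(\F_7)$ as a quotient. These have subgroups of index $10$, $10$, $14$, $14$. This contradicts the theorem of Jones.

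So $\mathcal N$ is elementary abelian of odd order. The field $L_0$ is totally ramified at $2$, because its maximal elementary abelian subfield $\Q(\mu_8)$ is. Its residue field at $2$ is $\F_2$, so by local class field theory $L/L_0$ is unramified. Thus $\epsilon(L)=\epsilon(L_0)$. If $y$ exceeds the depth of $F_m$, then $I^y$ has index at least $2^m$ in $\Gal(L_0/\Q)$. Hence
\[
[L_0:\Q]\,\epsilon(L_0)\ge\frac{2^7}4+\frac{2^8}8+\frac{2^9}8=128 .
\]
By \eqref{degree} we get $|\mathcal N|\le2090/(128\log2)<24$. So $|\mathcal N|$ is $9$ or a prime $\ell$.

Let $S$ be a Sylow $2$-subgroup of $\mathcal G$. Its fixed field has degree $|\mathcal N|$, so the theorem of Jones excludes $9$. Suppose $|\mathcal N|=\ell$. The centralizer $S_0$ of $\mathcal N$ in $S$ is normal in $\mathcal G$, and $S/S_0$ is abelian. The fixed field of $S_0$ is then a cyclic extension of degree $\ell$ of an abelian field $k\subset L_0$. It is unramified over $k$ for the same reason as before. The bound on the depth gives $k\subset\Q(\mu_{32})$. But $\Q(\mu_{32})$ has class number one, a contradiction.
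\end{proof}

\subsection{Proofs of Theorem \ref{MThm1} (b) and Corollary \ref{Cor}}

Let $T\subset V$ be a stable lattice. Let $L$ be the Galois closure over $\Q$ of the splitting field of $T/2T$. The groups $G_{\Q_2}^y$ are normal in $G_{\Q_2}$, which maps onto $\Gal(\Q(i)/\Q)$. So Propositions \ref{exist} and \ref{ramif} show that $L$ has depth at most $17/4$. By Proposition \ref{twogroup}, $G$ acts on $T/2T$ through a $2$-group. Thus $V$ is Eisenstein, and case (a) applies. This completes the proof of Theorem \ref{MThm1}.

Now let $X$ be smooth and proper over $\Z[i]$, and let $n\le5$. The representation $H^n(X_{\bar\Q},\Q_2)$ has conductor one and weights in $[0,n]$, by smooth proper base change and the crystalline comparison theorem. So its Jordan--H\"older factors over $\bar\Q_2$ are characters $\psi^{a,b}$ with $a,b\ge0$ and $a\equiv b\pmod4$. Deligne's purity theorem gives $a+b=n$. Hence $a=b$ or $\{a,b\}=\{0,4\}$. The assertion on Hodge numbers follows from the Hodge--Tate decomposition. A Calabi--Yau threefold has $h^{3,0}=1$, so it is excluded. \qed

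\subsection{Some remarks}\label{remarks}

\subsubsection{Optimality of the ranges of weights}

The space $S_7(\Gamma_1(4))$ has dimension two and is spanned by newforms. Their local components at $2$ are principal series which become unramified over $\Q_2(i)$. By local-global compatibility \cite{Sa}, the associated $2$-adic representations have conductor one over $\Q(i)$, with weights $0$ and $6$. They are Eisenstein, by Tate's theorem on two-dimensional mod $2$ representations unramified outside $2$. They remain absolutely irreducible over $\Q(i)$. Indeed, otherwise they would contain a character $\psi^{6,0}$ or $\psi^{0,6}$, and these do not exist. So Theorem \ref{MThm1} fails for $[0,6]$.

For $p\ge7$, the series $\theta E_4=240\sum n\sigma_3(n)q^n$ is a non-zero cuspidal eigenform modulo $p$, of level one and weight $p+5$. By the Deligne--Serre lifting lemma, its eigenvalues lift to those of a cusp form of the same level and weight. The associated representation is irreducible of conductor one, with weights $0$ and $p+4$. It is Eisenstein by construction. So Theorem \ref{MThm2} fails for $[0,p+4]$.

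These examples concern Galois representations. We do not construct a scheme over $\Z[i]$ which realizes the exception $h^{4,0}$ in Corollary \ref{Cor}.

\subsubsection{The role of GRH}

Already for weights in $[0,3]$, the proof of Proposition \ref{ramif} gives depth at most $7/2$. This bounds the root discriminant by $2^{9/2}=22.62\ldots$. Odlyzko's unconditional lower bounds tend to $4\pi e^{\gamma_0}=22.38\ldots$. So this method does not give Corollary \ref{Cor} unconditionally in degree three. By Theorem \ref{MThm1} (a), however, the conclusion in degree $n\le5$ holds without GRH whenever the Galois action on $H^n(X_{\bar\Q},\F_2)$ is unipotent.

\begin{thebibliography}{Fo3}

\bibitem[Ab]{Ab} V. A. Abrashkin, \emph{Modular representations of the Galois group of a local field, and a generalization of the Shafarevich conjecture}, Math. USSR-Izv. \textbf{35} (1990), 469--518.

\bibitem[Be]{Be} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004), 1473--1498.

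\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. \textbf{11} (2023), 507--562.

\bibitem[CL]{CL} X. Caruso and T. Liu, \emph{Some bounds for ramification of $p^n$-torsion semi-stable representations}, J. Algebra \textbf{325} (2011), 70--96.

\bibitem[CP]{CP} C. Cornut and M. Peche Irissarry, \emph{Harder--Narasimhan filtrations for Breuil--Kisin--Fargues modules}, Ann. H. Lebesgue \textbf{2} (2019), 415--480.

\bibitem[\v Co]{Co} P. \v Coupek, \emph{Ramification bounds via Wach modules and $q$-crystalline cohomology}, arXiv:2410.23453.

\bibitem[DL]{DL} H. Du and T. Liu, \emph{A prismatic approach to $(\vphi,\hat G)$-modules and $F$-crystals}, arXiv:2107.12240.

\bibitem[Fa]{Fa} L. Fargues, \emph{La filtration de Harder--Narasimhan des sch\'emas en groupes finis et plats}, J. Reine Angew. Math. \textbf{645} (2010), 1--39.

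\bibitem[Fo1]{Fo1} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem[Fo2]{Fo2} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Progr. Math. \textbf{87} (1990), 249--309.

\bibitem[Fo3]{Fo3} J.-M. Fontaine, \emph{Sch\'emas propres et lisses sur $\Z$}, Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan Book Agency (1993), 43--56.

\bibitem[Ha]{Ha} S. Hattori, \emph{On a ramification bound of torsion semi-stable representations over a local field}, J. Number Theory \textbf{129} (2009), 2474--2503.

\bibitem[Jo]{Jo} J. W. Jones, \emph{Number fields unramified away from $2$}, J. Number Theory \textbf{130} (2010), 1282--1291.

\bibitem[La]{La} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

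\bibitem[LW]{LW} B. Levin and C. Wang-Erickson, \emph{A Harder--Narasimhan theory for Kisin modules}, Algebr. Geom. \textbf{7} (2020), 645--695.

\bibitem[Li]{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 633--674.

\bibitem[Od]{Od} A. M. Odlyzko, \emph{Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results}, S\'em. Th\'eor. Nombres Bordeaux \textbf{2} (1990), 119--141.

\bibitem[Oz]{Oz} Y. Ozeki, \emph{Torsion representations arising from $(\vphi,\hat G)$-modules}, J. Number Theory \textbf{133} (2013), 3810--3861.

\bibitem[Po]{Po} G. Poitou, \emph{Sur les petits discriminants}, S\'em. Delange--Pisot--Poitou \textbf{18} (1976/77), exp.\ 6.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974), 241--280.

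\bibitem[Sa]{Sa} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129} (1997), 607--620.

\bibitem[Se]{Se} J.-P. Serre, \emph{Local Fields}, Grad. Texts in Math. \textbf{67}, Springer, 1979.

\bibitem[Wi]{Wi} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 59--89.

\end{thebibliography}

\end{document}
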